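# Marker Tables: Making History-Independent Dictionaries Deterministic and Implicit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that strong history independence requires neither randomness nor metadata. A *marker table* stores a set of $n$ integers of $w$ bits in an array of exactly $n$ words, in an order that depends only on the set. It supports insertion, deletion, rank, and selection deterministically, in $(\log n+\log w)^{O(1)}$ worst-case time. To our knowledge, every earlier strongly history-independent dictionary with linear space and subpolynomial operation time is randomized. We also show that a little free space allows an exponentially more stable layout. With $(1+\varepsilon)n$ cells, there is a fixed placement rule under which every update moves only $(\log(w/\varepsilon))^{O(1)}$ keys. For a polynomial universe and constant $\varepsilon$, this is $(\log\log n)^{O(1)}$, whereas the best previous deterministic bound is $O(\log^2 n)$.

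## 1 Introduction

A dictionary is ***strongly history independent*** if an observer who inspects its memory at several moments learns nothing beyond its contents at those moments [18]. This is essentially equivalent to giving each set a single memory representation, possibly depending on random choices made at initialization [11].

Zip trees [21] and zip-zip trees [10] make the shape of a search tree history independent by giving each key a random rank. Gila, Goodrich, and Tarjan [10] reduce the rank metadata to $O(1)$ expected bits per key, but that variant loses history independence, and they ask whether this trade-off is necessary. Hiding the history also requires placing the nodes canonically in memory. The standard method is history-independent hashing [4], which adds empty cells and more randomness. The resulting time bounds fail against an adversary who chooses keys after seeing the random bits, although an adversary who can see the memory is the reason for wanting history independence.

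It is therefore natural to ask whether either resource is needed. The classical evidence suggests that randomness is. When the shape of a linked representation depends only on the number of keys, some operation takes $\Omega(\sqrt n)$ or $\Omega(n^{1/3})$ time, depending on the model [1, 19, 20]. For integer keys, tries have a canonical shape, but their nodes still need addresses.

In this paper, we remove both resources for $w$-bit integer keys.

- ***Marker tables*** (Theorem 1) form a deterministic ordered dictionary whose entire state is the number $n$ and a canonical permutation of the $n$ keys. There are no ranks, pointers, hash functions, or empty cells. Every operation takes $\operatorname{polylog}(nw)$ time in the worst case.
- ***Sparse marker tables*** (Theorem 2) place every set of at most $n$ keys canonically in $(1+\varepsilon)n$ cells, so that each update moves $\operatorname{polylog}(w/\varepsilon)$ keys.

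The closest earlier result is that of Berger, Kuszmaul, Polak, Tidor, and Wein [3] on memoryless worker-task assignment. In our terms, they place $n$ keys from a universe of size $U=2^w$ canonically in $n$ cells with $O(\log n\log(nU))$ moves per update. They bound moves rather than running time, and we know of no better deterministic bound that uses extra cells. Theorem 1 gives efficient operations and replaces their dependence on $\log U$ by a polynomial in $\log\log U$. For constant $\varepsilon$, Theorem 2 makes the entire bound polynomial in $\log\log U$.

Some dependence on $w$ in Theorem 1 is unavoidable, since an update must move $\Omega(n)$ keys when $U$ is a sufficiently high tower [3]. The dependence on $\varepsilon$ in Theorem 2 is optimal up to its exponent, since even randomized rules need $\Omega(\log\varepsilon^{-1}/\log\log\varepsilon^{-1})$ expected moves [12].

Our exponents are large, so marker tables are not a practical replacement for zip trees. Theorem 2 uses the probabilistic method and bounds moves, not time.

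**Additional Prior Work.** Randomized history-independent dictionaries have well-understood time-space trade-offs [12, 14]. Moran, Naor, and Segev [16] give deterministic history-independent storage for write-once memories, without deletions. Dictionaries that store only a permutation of their keys are called ***implicit***. Munro [17] and Franceschini and Grossi [8] give efficient ones, whose layouts depend on the history. We borrow Munro's method of encoding a bit in the order of two keys.

Our main tool is a canonical way to divide a sorted set into groups. Such divisions are known with randomness [2] and without it [15], but one update can then regroup a large number of keys. Our groups grow and shrink a few keys at a time, at every scale.

## 2 A Review of Adapters

In this section, we review how to store several arrays in one without gaps. The construction is a version of the two-way adapters of Li, Liang, Yu, and Zhou [13], who also compose adapters along a tree. We prove the forms that we need.

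We use a word RAM with $w\ge2$ bits per word. An operation may use $\operatorname{polylog}(nw)$ words of scratch space, which it erases before returning. Logarithms are to base two, $[a,b)$ is an interval of integers, and $y_+=\max(y,0)$.

**Lemma 1.** *For all $a,b\ge0$ with $a+b\le2^\ell$, there is a bijection $\pi_{a,b}:[0,b)\to[a,a+b)$ that can be evaluated and inverted in $\operatorname{poly}(\ell)$ time. Changing $a$ or $b$ by one changes $O(\ell)$ of the **links** $(i,\pi_{a,b}(i))$, and these can be listed in $\operatorname{poly}(\ell)$ time.*

*Proof.* Let $I=[0,b)$ and $I'=[a,a+b)$. The residue classes modulo $1,2,4,\ldots,2^\ell$ form a binary tree with leaves $[0,2^\ell)$. For a class $C$, let $d(C)=|I\cap C|-|I'\cap C|$. The intervals have equal length, so $d(C)\in\{-1,0,1\}$, and $d=0$ at the root.

If $d(C)\ne0$, then one child of $C$ has the same value and the other has value $0$. Following nonzero children leads to a leaf, the representative of $C$. Link each element of $I\cap I'$ to itself. Whenever two siblings have values $1$ and $-1$, link their representatives. Every leaf with a nonzero value is linked exactly once, at its lowest ancestor of value $0$.

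A link can be followed by walking up and then down the tree. The link formed at a node depends only on the leaves below it. Changing $a$ or $b$ by one affects at most two leaves, and hence only the links formed on two paths. ∎

**Many Stacks.** Suppose that each $\ell$-bit ***name*** has a stack of items, with $H\le2^\ell$ items in total. An item is identified by its name and its height in the stack. For a bit string $u$, let $c(u)$ count the items whose names begin with $u$.

**Lemma 2.** *There is a bijection from the items to $[0,H)$ that depends only on the stack sizes. Given access to $c$, it can be evaluated and inverted in $\operatorname{poly}(\ell)$ time. A push or pop moves $O(\ell^2)$ other items, which can be listed in $\operatorname{poly}(\ell)$ time.*

*Proof.* We give an item a position relative to each prefix of its name. Relative to the full name, its position is its height, counted from $0$. Position $p$ relative to $u0$ becomes $p$ relative to $u$, and position $p$ relative to $u1$ becomes $\pi_{c(u0),c(u1)}(p)$. Positions relative to the empty prefix give the bijection.

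A push or pop changes $O(\ell)$ links at each of $\ell$ prefixes. An item moves only if it uses a changed link. Each link is used by one item, which we find by inverting the maps below it. ∎

**Directories.** The same method can store the counts on which it relies.

**Lemma 3.** *Suppose that every prefix of each of $m$ names has a **header** of $O(\ell)$ bits. The headers have a canonical encoding, the **directory**, of $O(m\ell^2)$ bits, from which any header can be read in $\operatorname{poly}(\ell)$ time. If headers are added, removed, or altered only at prefixes of $k$ names, then the changed bits of the directory can be listed in $\operatorname{poly}(k\ell)$ time.*

*Proof.* Let $z(u)$ count the headers at $u$ and its extensions. Add $z(u0)$ and $z(u1)$ to the header of $u$, and give all headers the same width. Relative to $u$, its own header has position $0$. Position $p$ relative to $u0$ becomes $1+p$, and position $p$ relative to $u1$ becomes $\pi_{1+z(u0),z(u1)}(p)$.

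The header of the empty prefix comes first, and we can locate any header after reading those of its proper prefixes. An update changes $O(k\ell)$ counts, each by $O(k\ell)$, so it changes $\operatorname{poly}(k\ell)$ links. We find the headers that move as in Lemma 2. ∎

## 3 Marker Tables

As a warm-up, use the keys themselves as names. Lemma 3 then gives a canonical dictionary with $O(nw^2)$ bits and $\operatorname{poly}(w)$ time per operation. To do better, we give the keys short names that are shared by many keys and that change for few keys in any update.

**Theorem 1.** *There is a deterministic data structure that represents any set $S$ of $n$ keys of $w$ bits by the number $n$ and an array of $n$ words, which holds the keys in an order determined by $S$. Insertion, deletion, rank, and selection take $\operatorname{polylog}(nw)$ worst-case time.*

Here the ***rank*** of a value is the number of smaller keys in $S$, and selection returns the key of a given rank. Together they give membership and predecessor search.

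**Markers.** Let $h=\lfloor\log w\rfloor+1$ and $g=2h+3$. For a bit string $u$, let $[u]$ be the interval of $w$-bit integers that begin with $u$. If $u$ has length $d$, where $1\le d\le w$, let $f(d)$ be $d$ with its lowest 1-bit cleared, as in a Fenwick tree [7]. Let $\hat u$ be the prefix of $u$ of length $f(d)$.

The interval $[\hat u]$ consists of an interval $L$, then $[u]$, then an interval $R$, where $L$ and $R$ may be empty. We call $(L,[u])$ and $([u],R)$ the two ***markers*** of $u$. A marker thus has a left side and a right side, which meet at a fixed point of the universe. We identify it by an $O(w)$-bit string of fixed length that encodes $u$ and the choice between the two markers.

**Lemma 4.** *(a) For keys $x<y$, at most $2h$ markers have $x$ in their left side and $y$ in their right side. They can be listed in $\operatorname{polylog} w$ time.*

*(b) Given any $g$ distinct keys, some marker has at least two of them in each side.*

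*Proof.* (a) Let $e$ be the length of the longest common prefix of $x$ and $y$. Such a marker belongs to a prefix of $x$ or $y$ whose length $d$ satisfies $f(d)\le e<d$. If the lowest 1-bit of $d$ has value $2^i$, then $d$ is the least multiple of $2^i$ exceeding $e$. So there are at most $h$ choices of $d$.

(b) Let $v$ be a longest prefix shared by two of the keys. Then $[v]$ contains exactly two of them, since among three, two would share the next bit. Repeating $u\mapsto\hat u$ takes $v$ to the empty string in at most $h$ steps. The other $2h+1$ keys lie in the at most $2h$ intervals $L$ and $R$ of these steps, so one of these intervals contains two keys. The opposite side of its marker contains $[v]$. ∎

The ***strength*** $s(\mu)$ of a marker $\mu$ is the smaller of the numbers of keys of $S$ in its two sides. Its ***position*** $r(\mu)$ is the number of keys of $S$ to the left of its meeting point. An insertion increases each of these by at most one.

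We add a ***sentinel*** marker of infinite strength, whose meeting point is to the left of the universe. We fix an order on all markers in which the sentinel is first.

**Lemma 5.** *Let $B\ge1$ be an integer.*

*(a) Any $B$ consecutive positions hold at most $g$ markers of strength at least $B$. These can be listed with $O(g)$ rank and selection queries.*

*(b) Every position from $0$ to $|S|$ is within $gB$ of a marker of strength at least $B$.*

*Proof.* (a) Suppose that a marker other than the sentinel has strength at least $B$ and a position from $i+1$ to $i+B$. Then the key of rank $i$ is in its left side, and the key of rank $i+B$ is in its right side. Apply Lemma 4(a), and compute the strengths and positions by rank queries.

(b) If $|S|<gB$, use the sentinel. Otherwise, take $gB$ consecutive keys spanning the given position, and apply Lemma 4(b) to every $B$th one. A side containing two of these samples contains more than $B$ keys. ∎

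**Windows.** At ***scale*** $B$, a marker is ***active*** if its strength is at least $B$. Its inner and outer radii are, respectively,
$$4g\min\bigl(B,(s(\mu)-2B)_+\bigr)\qquad\text{and}\qquad 20g\min\bigl(B,(s(\mu)-B)_+\bigr).$$
Its ***window*** of radius $\rho$ consists of the keys with ranks in $[r(\mu)-\rho,\,r(\mu)+\rho)$. As a marker gains strength, its outer window opens fully before its inner window begins to open.

By Lemma 5(b), applied with $3B$, every key lies in an inner window. The ***owner*** of a key at scale $B$ is the first marker whose inner window contains it.

**Lemma 6.** *At any scale $B$, inserting a key $x$ changes the radii or windows of only $O(g^2)$ markers, all within $O(gB)$ positions of the rank of $x$. Each window changes by $O(g)$ keys.*

*Proof.* A radius changes only if the strength increases to a value greater than $B$ and at most $3B$. In that case, $x$ lies in a side with at most $3B$ keys, so it is within $3B$ positions of the marker. A window whose radius is unchanged changes only if it now contains $x$.

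Hence every affected marker is active after the insertion and is within $O(gB)$ positions of $x$. Lemma 5(a) bounds the number of such markers. Each radius changes by at most $20g$. ∎

**Names.** For now, assume that $n\le N$ for a fixed capacity $N$. Let $J=\lceil\log N\rceil+1$, and use the scales $B_j=2^jB_0$, where $B_0$ is chosen below.

We shorten marker identifiers by one round of deterministic coin tossing [6]. Suppose that $\mu$ owns $x$ at scale $B_j$. For every other marker $\nu$ whose outer window contains $x$, record the first bit index at which $\mu$ and $\nu$ differ, together with the bit of $\mu$ there. The set of these records is the $j$th ***color*** of $x$. By Lemma 5(a), it has a fixed-length encoding of $O(g^3)$ bits.

The name of $x$ is the concatenation of its colors $J-1,\ldots,0$. It has $\ell=\Theta(g^3J)$ bits. The keys whose names begin with a given string form a ***class***, and the keys with a given full name form a ***bucket***. We consider only nonempty classes and buckets.

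**Lemma 7.** *(a) Each bucket has at most $8gB_0$ keys.*

*(b) If $n>B_0$, then there are $O(gJn/B_0)$ buckets.*

*(c) For any value $y$ and any prefix length, $O(g^2J)$ classes have minimum at most $y$ and maximum at least $y$.*

*(d) An update changes the names of $O(g^3J)$ keys. These keys, with their old and new names, can be found in $\operatorname{poly}(\ell)$ time plus $\operatorname{poly}(\ell)$ rank and selection queries to the old set.*

*Proof.* We first show that keys with equal colors $J-1,\ldots,j$ have the same owner at scale $B_j$, so that their ranks differ by less than $8gB_j$. This holds for $j=J$, where the sentinel owns every key.

For $j<J$, the ranks differ by less than $16gB_j$, by induction. Suppose that the owners are $\mu\ne\nu$. Both have positive inner radius and hence outer radius $20gB_j$. Each key therefore lies in the outer window of the other's owner. The two colors then record opposite bits at the first index where $\mu$ and $\nu$ differ. A color records only bits of its own marker, so the colors differ, a contradiction. Taking $j=0$ gives (a).

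Consecutive keys have different $j$th colors only if a window at scale $B_j$ ends between them. There are at most $g(n/B_j+1)$ active markers at that scale. Summing over $j$ gives (b).

For (c), suppose that the prefix ends within color $j$. The classes in question lie within $16gB_j$ ranks of $y$. At each scale $B_i$ with $i\ge j$, only $O(g^2)$ windows end in this range, by Lemma 5(a). So the range meets $O(g^2J)$ classes.

For (d), a key changes its name only if it enters or leaves a window. Lemma 6 bounds the number of such keys. We list the relevant markers by Lemma 5(a), compare their old and new windows, and compute the names from their definition. Queries to the new set can be answered from the old set and the updated key. ∎

**The Layout.** Let $B_0=C\ell^3$ for a sufficiently large constant $C$. If $n\le B_0$, we store the keys in sorted order. Otherwise, we proceed as follows.

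1. Sort each bucket and divide it into consecutive ***pairs***, followed by at most one ***single*** key. Each name now has a stack of pairs and a stack of singles. Let $P$ be the total number of pairs.
2. Apply Lemma 2 to the pairs and, separately, to the singles. The pair at position $p$ occupies cells $2p$ and $2p+1$. The single at position $p$ occupies cell $\pi_{2P,\,n-2P}(p)$.
3. Give each class a header containing its numbers of pairs and singles, and the names of the buckets holding its minimum and maximum. Form the directory of Lemma 3.
4. Store the pair at position $p$ in decreasing order if bit $p$ of the directory exists and is $1$, and in increasing order otherwise.

By Lemmas 3 and 7(b), the directory has $O(\ell^3n/B_0)$ bits. For large $C$, this is at most $n/4$, and there are at most $n/2$ singles. Hence $P\ge n/4$, and Step 4 encodes the whole directory. The resulting array is a permutation of $S$ that depends only on $S$ and $N$.

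*Proof (of Theorem 1).* One comparison reveals any bit of the directory. We can therefore read any header, and then any bucket, in $\operatorname{poly}(\ell)$ time. In particular, we can find the size, minimum, and maximum of any class.

To compute the rank of $y$, traverse the binary trie of classes from its root. Add the size of a class that lies entirely below $y$, and skip a class that lies entirely above $y$. Otherwise, visit its children, or read it if it is a bucket. By Lemma 7(c), we visit $\operatorname{poly}(\ell)$ classes. Selection uses the same traversal, comparing the requested rank with the ranks of each class's minimum and maximum.

For an update, we compute all changes in scratch space before writing to the array. Lemma 7(d) gives $\operatorname{poly}(\ell)$ affected buckets. We read them, form their new contents, and recompute the headers on their paths from the bottom up. The stack sizes change by $\operatorname{poly}(\ell)$ in total, so Lemmas 1 and 2 list the pairs and singles that move. Lemma 3 lists the directory bits that change. We then write the affected buckets and the moved items, and orient every pair that was written or whose bit changed. No other cell differs between the two layouts. If either set has at most $B_0$ keys, we simply rebuild the array. All operations thus take $\operatorname{poly}(\ell)=\operatorname{polylog}(Nw)$ time.

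Finally, we remove the capacity by using groups of increasing size, a standard device for implicit structures [9]. For $i\ge0$, store the keys with ranks in $[2^i-1,\,2^{i+1}-1)$ in the cells with those indices, as a table of capacity $2^i$. The group sizes are determined by $n$. A query consults $O(\log n)$ groups, and an update passes at most one key between each two consecutive groups. ∎

Theorem 1 also gives a deterministic memory allocator for other history-independent structures.

**Corollary 1.** *A memory of $2^w$ words, of which $m$ are nonzero, can be represented canonically by the number $m$ and exactly $2m$ words. Reads and writes take deterministic worst-case time $\operatorname{polylog}((m+1)w)$.*

*Proof.* Store each nonzero cell as a $2w$-bit key, consisting of its address followed by its value. ∎

## 4 Sparse Marker Tables

In this section, we allow empty cells and reduce the number of moves.

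**Theorem 2.** *Let $n\le2^w$ and $0<\varepsilon\le1/2$. One can assign to every set $S$ of at most $n$ keys of $w$ bits an injection $\varphi_S:S\to[0,(1+\varepsilon)n)$, so that $\varphi_S$ and $\varphi_{S\cup\{x\}}$ always disagree on at most $\operatorname{polylog}(w/\varepsilon)$ keys.*

We use only $O(\log w)$ scales, so each step must merge polynomially many arrays. The occupied addresses of these arrays lie in a few long intervals. A fixed hash function handles all but a few addresses of any such input, and we reserve cells for the exceptions before they are needed.

**Merging a Few Long Intervals.** Fix integers $k\ge1$ and $1/\delta\ge4$, both at most $2^{O(w)}$. A ***configuration*** gives each marker $\mu$ two integer ***endpoints*** $0\le\alpha_\mu\le\beta_\mu\le2^{O(w)}$, with $\beta_\mu>0$ for at most $k$ markers. The distance between two configurations is the sum of the absolute differences of their endpoints.

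**Lemma 8.** *There is an integer $\Lambda=O(k^3w/\delta^2)$ with the following property. Define the items of a configuration to be the pairs $(\mu,i)$ with $\max(\alpha_\mu,\Lambda)\le i<\beta_\mu$. Every configuration with $V$ items can be assigned an injection of its items into $[0,(1+\delta)V+\Lambda)$, so that the injections of configurations at distance $d$ differ on at most $d\cdot\operatorname{polylog}(w/\delta)$ items.*

*Proof.* Two configurations at distance $d$ are joined by $d$ unit steps through configurations with at most $2k$ markers. After doubling $k$, it therefore suffices to consider one unit step. For a large integer constant $C$, set
$$b=Cw/\delta^2,\qquad E=6kb,\qquad G=2(2k+1)E,\qquad Q=2kG,\qquad \Lambda=5Q.$$
The first $(2k+1)E$ cells form a ***reserve***. The later cells are divided into ***containers*** $1,2,\ldots$, each consisting of $Q/b$ ***bins*** of $(1+\delta)b$ cells. Only $2^{O(w)}$ containers are ever used.

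*The hash functions.* Independently give every possible item a random preference order on the containers and a random bin index. Let $H_t$ send an item to that bin of its favorite among the first $t$ containers, as in rendezvous hashing [22]. Thus $H_{t+1}$ agrees with $H_t$, except on items that it sends to container $t+1$. We fix the random choices so that the following holds.

> $(*)$ If $X$ is the item set of a configuration and $|X|\le tQ$, then any $k$ bins together receive at most $(1+\delta)kb$ items of $X$ under $H_t$.

Here we allow endpoints up to $G$ beyond their stated bound. For one choice of $X$, $t$, and bins, the expected number of items is at most $kb$. By a Chernoff bound, the failure probability is at most $e^{-\delta^2kb/3}=e^{-Ckw/3}$. There are $2^{O(kw)}$ choices, so $(*)$ can be achieved when $C$ is large.

Call a bin ***overfull*** if it receives more than $(1+\delta)b$ items. In the setting of $(*)$, fewer than $k$ bins are overfull, and together they receive at most $2kb$ items. Also, since $k$ divides $Q/b$, each container receives at most $(1+\delta)Q$ items.

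*Ordinary items.* Let $t=\lfloor V/Q\rfloor+2$ and $q=2(V\bmod Q)$. Among the items that $H_{t+1}$ sends to container $t+1$, the smallest $q$ use $H_{t+1}$, or all of them do if there are fewer than $q$. Every other item uses $H_t$.

When $V\bmod Q=Q-1$, we have $q\ge(1+\delta)Q$, so the assignment is exactly $H_{t+1}$. Hence a unit step changes the bins of $O(1)$ items, even if it changes $t$.

Each bin stores its smallest items, up to $(1+\delta)b$ of them, using Theorem 1 with $O(w)$-bit keys. Any other items are ***surplus***. A unit step causes $O(1)$ updates to these tables, and so $\operatorname{polylog}(w/\delta)$ moves. It changes the set of surplus items by $O(1)$.

*Surplus items.* We use shifted grids, in the manner of [5]. For $0\le\tau\le2k$, let grid $\tau$ consist of the integers congruent to $(2\tau+1)E$ modulo $G$. Round each $\alpha_\mu$ down to this grid, stopping at $0$, and raise each $\beta_\mu$ to the next larger grid point. Let $X_\tau$ be the resulting item set.

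Since $\Lambda\ge G$, markers with $\beta_\mu=0$ contribute no items to $X_\tau$. So $(*)$ applies to $X_\tau$. This set contains all the current items, and $V\le|X_\tau|\le V+Q$.

List, in sorted order, the items of $X_\tau$ that lie in an overfull bin when $X_\tau$ is hashed by $H_{t'}$ for some
$$t'\in\lfloor|X_\tau|/Q\rfloor+\{1,2,3\}.$$
This list depends only on $X_\tau$, and it has at most $E$ entries by $(*)$. Both $t$ and $t+1$ are among the three values of $t'$. The items assigned to any bin form a subset of those it receives from $X_\tau$ under $H_t$ or under $H_{t+1}$. Hence the list contains every surplus item.

Let $p_\tau$ be the smaller of $E$ and the distance from grid $\tau$ to the nearest endpoint. For each $i<p_\tau$, grid $\tau$ ***offers*** reserve cell $\tau E+i$ to entry $i$ of its list, if there is one. A surplus item takes the first cell offered to it.

All grid points are odd multiples of $E$. So a nonzero endpoint is at distance less than $E$ from at most one grid, and a zero endpoint from none. There are at most $2k$ nonzero endpoints, so some grid has $p_\tau=E$. Every surplus item therefore receives an offer.

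A unit step changes at most one $p_\tau$, and changes it by one. It changes $X_\tau$ only when an endpoint steps onto or off grid $\tau$, in which case $p_\tau\le1$ both before and after the step. Thus only $O(1)$ offers change, and $O(1)$ surplus items move.

Finally, the number of cells used is at most $G/2+(t+1)(1+\delta)Q\le(1+\delta)V+5Q$. ∎

**The Hierarchy.** For sufficiently large integer constants $C_1$ and $C_2$, let
$$1/\delta=\lceil C_1\varepsilon^{-1}\log w\rceil,\qquad B_0=(w/\delta)^{C_2},\qquad B_{j+1}=\lceil B_j^{1.05}\rceil.$$
These scales replace those of Section 3. If $n<B_1$, then Theorem 1 already implies Theorem 2. Otherwise, let $D$ be the largest index with $B_{D+1}\le n$. Then $D=O(\log w)$ and $n\le B_D^{1.11}$.

For $0\le j\le D$, we apply Lemma 8 with $k_j=\Theta(g^2B_j^{0.11})$, taking a sufficiently large implied constant. Let $\Lambda_j$ be the resulting value of $\Lambda$. These values are nondecreasing, and $\Lambda_j\le\sqrt{B_j}$ by the choice of $C_2$.

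At level $j$, which uses scale $B_j$, each marker has a ***volume*** $V_j(\mu)$, defined below, and a ***capacity***
$$M_j(\mu)=\lceil(1+\delta)V_j(\mu)\rceil+\min\bigl(2\Lambda_j,(s(\mu)-B_j)_+\bigr).\tag{1}$$
The volume will be positive only if the inner radius is positive. In that case, the last term of (1) is $2\Lambda_j$. Inactive markers have capacity $0$.

We give the keys distinct level-$j$ ***addresses*** $(\mu,i)$ with $\Lambda_j\le i<M_j(\mu)$. At level $0$, the volume of $\mu$ is the number of keys it owns. We arrange these keys by Theorem 1, starting at address $(\mu,\Lambda_0)$.

To pass to level $j+1$, let $\rho(\nu)$ be the inner radius of $\nu$ at scale $B_{j+1}$, and define the ***threshold***
$$\theta(\mu,\nu)=20g\min\Bigl(B_j,\ \bigl(\rho(\nu)-|r(\mu)-r(\nu)|\bigr)_+\Bigr).$$
For $0\le i<20gB_j$, the ***parent*** of $(\mu,i)$ is the first marker $\nu$ with $\theta(\mu,\nu)>i$. A parent exists, because Lemma 5(b) gives a marker of inner radius $4gB_{j+1}$ within $3gB_{j+1}$ positions of $\mu$. Lemma 9 below shows that $M_j(\mu)\le20gB_j$.

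The indices $i<M_j(\mu)$ for which $(\mu,i)$ has parent $\nu$ form the interval $[\alpha_\mu,\beta_\mu)$, where
$$\beta_\mu=\min\bigl(M_j(\mu),\theta(\mu,\nu)\bigr),\qquad \alpha_\mu=\min\Bigl(\beta_\mu,\ \max_{\nu'\text{ before }\nu}\theta(\mu,\nu')\Bigr),\tag{2}$$
and an empty maximum is $0$. If $\beta_\mu>0$, then $\mu$ is active at level $j$ and lies within $4gB_{j+1}$ positions of $\nu$. By Lemma 5(a), there are at most $k_j$ such markers. So (2) defines a configuration for $\nu$.

Let $V_{j+1}(\nu)=\sum_\mu(\beta_\mu-\alpha_\mu)$. If Lemma 8 places an item of this configuration in cell $p$, we map that item to the address $(\nu,\Lambda_{j+1}+p)$. This is within the capacity (1).

After level $D$, we apply Lemma 8 once more, with $\alpha_\mu=0$ and $\beta_\mu=M_D(\mu)$. This is allowed because at most $g(n/B_D+1)\le k_D$ markers are active. The composition of all these injections is $\varphi_S$.

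**Space Analysis.** The next lemma bounds individual capacities as well as their total.

**Lemma 9.** *The level-$j$ capacities of the markers whose positions lie in a closed interval of length $y$ sum to at most $(1+2\delta)^{j+1}(y+10gB_j)$. In particular, $M_j(\mu)\le20gB_j$.*

*Proof.* We use induction on $j$. The volume of these markers comes from an interval of length $y+8gB_j$. Their total volume is therefore at most $(1+2\delta)^j(y+10gB_j)$. For $j=0$, this follows by counting keys. For $j>0$, it follows from the induction hypothesis and $10B_{j-1}\le2B_j$.

At most $g(y/B_j+1)$ of the markers are active. Rounding and the last term of (1) add at most $2\sqrt{B_j}+1$ for each, which is at most $\delta(y+B_j)$ in total. This proves the first claim. For the second, take $y=0$ and note that $(1+2\delta)^{D+1}\le1+\varepsilon/2$ by the choice of $C_1$. ∎

Since $n\ge B_D^{1.05}$, we have $10gB_D\le\delta n$ and $\Lambda_D\le\delta n$. Thus every value of $\varphi_S$ is less than
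$$(1+\delta)(1+\varepsilon/2)(n+10gB_D)+\Lambda_D\le(1+\varepsilon)n.$$

**Move Analysis.** The construction at one level depends on the capacities of the level below, but not on where individual keys were placed. For this reason, the costs of the levels add rather than multiply.

*Proof (of Theorem 2).* It remains to compare $S$ with $S\cup\{x\}$. At each level, we can ignore markers that are inactive after the insertion, since their capacities are zero for both sets.

First consider the thresholds between levels $j$ and $j+1$. If $\theta(\mu,\nu)$ changes, then either $\rho(\nu)$ changes or $x$ lies between the meeting points of $\mu$ and $\nu$. Also, $\mu$ and $\nu$ are within $4gB_{j+1}+1$ positions of each other. Together with Lemma 6, this puts both markers within $O(gB_{j+1})$ positions of $x$. Hence there are $O(g^2)$ choices of $\nu$.

For a fixed $\nu$, the quantity $\rho(\nu)-|r(\mu)-r(\nu)|$ changes by at most $4g+1$. The threshold changes only if this quantity is between $-4g-1$ and $B_j+4g+1$. By Lemma 5(a), this leaves $O(g)$ choices of $\mu$. Each threshold changes by $O(g^2)$, so the absolute changes of all thresholds sum to $O(g^5)$.

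Next, a marker at level $j$ changes its capacity or configuration only if it is within $O(gB_j)$ positions of $x$. For the volumes at level $0$, this follows from Lemma 6. At level $j+1$, a configuration changes only through a changed capacity or threshold of a marker within $4gB_{j+1}+1$ positions. The last term of (1) changes only for markers within $2B_j$ positions of $x$, and then by one. The implied constant does not grow with $j$, since $B_j\le B_{j+1}/2$. Thus $O(g^2)$ markers are affected at each level.

Let $\Delta_j$ be the sum of the absolute changes of the level-$j$ capacities. By Lemma 6, $O(g^3)$ keys change owners at level $0$, so $\Delta_0=O(g^3)$.

Each pair $(\mu,i)$ with $0\le i<M_j(\mu)$ contributes to exactly one volume at level $j+1$. The insertion creates or destroys $\Delta_j$ such pairs and changes the parents of $O(g^5)$ others. Rounding and the last term of (1) contribute $O(1)$ per affected marker. Therefore
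$$\Delta_{j+1}\le(1+\delta)\Delta_j+O(g^5).$$
Since $(1+\delta)^D\le2$, we get $\Delta_j=O(Dg^5)=O(g^6)$ for every $j$.

By (2), each of the $O(g^2)$ affected configurations at a level changes by distance $O(g^6)$. The same holds for the final configuration. Lemma 8 now shows that the map from each level to the next, and the final map, change on only $\operatorname{polylog}(w/\varepsilon)$ addresses.

At level $0$, we make $O(g^3)$ updates to tables of $O(gB_0)$ keys. By Theorem 1, these also move $\operatorname{polylog}(w/\varepsilon)$ keys.

A key changes its final cell only if its level-$0$ address changes, or if one of these maps changes at an address it used. Each address is used by at most one key. Summing over the $O(\log w)$ levels completes the proof. ∎

## 5 Future Work

The main remaining question is whether the move bound of Theorem 2 can be matched in running time. This would give a deterministic, strongly history-independent dictionary with linear space and $(\log\log U)^{O(1)}$ time per operation. It would also be interesting to reduce the time in Theorem 1 to $O(\log n)$ for polynomial universes, matching zip trees. Finally, the known lower bound in terms of the universe alone is $\Omega(\log^*U)$ [3], so the dependence on $\log\log U$ that our markers introduce may not be optimal.

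## References

1. Andersson, A., Ottmann, T.: New tight bounds on uniquely represented dictionaries. SIAM J. Comput. 24(5), 1091–1103 (1995)
2. Bender, M.A., Farach-Colton, M., Goodrich, M.T., Komlós, H.: History-independent dynamic partitioning: Operation-order privacy in ordered data structures. In: PODS (2024)
3. Berger, A., Kuszmaul, W., Polak, A., Tidor, J., Wein, N.: Memoryless worker-task assignment with polylogarithmic switching cost. In: ICALP (2022). arXiv:2008.10709
4. Blelloch, G.E., Golovin, D.: Strongly history-independent hashing with applications. In: FOCS (2007)
5. Chan, T.M.: Approximate nearest neighbor queries revisited. Discrete Comput. Geom. 20 (1998)
6. Cole, R., Vishkin, U.: Deterministic coin tossing with applications to optimal parallel list ranking. Information and Control 70(1) (1986)
7. Fenwick, P.M.: A new data structure for cumulative frequency tables. Software: Practice and Experience 24(3) (1994)
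8. Franceschini, G., Grossi, R.: Optimal worst-case operations for implicit cache-oblivious search trees. In: WADS (2003)
9. Frederickson, G.N.: Implicit data structures for the dictionary problem. J. ACM 30(1) (1983)
10. Gila, O., Goodrich, M.T., Tarjan, R.E.: Zip-zip trees: Making zip trees more balanced, biased, compact, or persistent. In: WADS (2023). arXiv:2307.07660
11. Hartline, J.D., Hong, E.S., Mohr, A.E., Pentney, W.R., Rocke, E.C.: Characterizing history independent data structures. Algorithmica 42, 57–74 (2005)
12. Kuszmaul, W.: Strongly history-independent storage allocation: New upper and lower bounds. In: FOCS (2023)
13. Li, T., Liang, J., Yu, H., Zhou, R.: Dynamic "succincter". In: FOCS (2023)
14. Li, T., Liang, J., Yu, H., Zhou, R.: Dynamic dictionary with subconstant wasted bits per key. In: SODA (2024). arXiv:2310.20536
15. Mehlhorn, K., Sundar, R., Uhrig, C.: Maintaining dynamic sequences under equality tests in polylogarithmic time. Algorithmica 17(2) (1997)
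16. Moran, T., Naor, M., Segev, G.: Deterministic history-independent strategies for storing information on write-once memories. In: ICALP (2007)
17. Munro, J.I.: An implicit data structure supporting insertion, deletion, and search in $O(\log^2 n)$ time. J. Comput. Syst. Sci. 33(1) (1986)
18. Naor, M., Teague, V.: Anti-persistence: History independent data structures. In: STOC (2001)
19. Snyder, L.: On uniquely represented data structures. In: FOCS (1977)
20. Sundar, R., Tarjan, R.E.: Unique binary search tree representations and equality-testing of sets and sequences. In: STOC (1990)
21. Tarjan, R.E., Levy, C., Timmel, S.: Zip trees. ACM Trans. Algorithms 17(4), 34:1–34:12 (2021)
22. Thaler, D.G., Ravishankar, C.V.: Using name-based mappings to increase hit rates. IEEE/ACM Trans. Networking 6(1) (1998)
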